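\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\X}{{\bf X}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\cl}{{\mathcal L}}
\newcommand{\ca}{{\mathcal A}}
\newcommand{\cn}{{\mathcal N}}
\newcommand{\p}{\partial}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Peaking and non-uniqueness in the Whitham equation]{Peaking and non-uniqueness at the highest wave of the full-dispersion Whitham equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the highest traveling wave of the Whitham equation, solitary or periodic, does not determine its own evolution. It is the initial value of infinitely many solutions which are classical for positive times. Consequently, entropy solutions are not unique, even when they are continuous and conserve momentum and energy. Reversing time, we obtain classical solutions which develop Whitham's square root cusp in finite time. The proof glues a steady core into a self-similar profile, and then corrects this profile to a solution of the full equation.
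\end{abstract}
\maketitle

\section{Introduction}

Whitham \cite{W,W1} introduced the equation
\begin{equation}\label{W}
u_t+\W u_x+2uu_x=0,\qquad \widehat{\W u}(k)=\sqrt{\frac{\tanh k}{k}}\,\hat u(k),
\end{equation}
in search of a simple model in which water waves can both break and peak.

Much is now known about its traveling waves. Small ones were constructed in \cite{EK,EGW}, and by Stefanov and Wright \cite{SW}, who also proved their spectral stability. At the other end of the family is a highest wave, whose crest is a cusp. Its existence is due to Ehrnstr\"om and Wahl\'en \cite{EW} in the periodic case, and to Truong, Wahl\'en and Wheeler \cite{TWW} on the line; see also \cite{ENW}. The shape of the cusp is described in \cite{EGV,EMV,Li}. Carter's computations \cite{Ca} show that periodic waves acquire more and more instabilities as they approach the highest one.

On the dynamical side, sufficiently steep data break \cite{H,SaW}. The singularities constructed in \cite{OP} are those of the Burgers equation, with H\"older exponents $1/3,1/5,\dots$, and dispersion is negligible in their formation. Peaking is a different phenomenon, since dispersion and nonlinearity balance exactly at a square root cusp. The simulations in \cite{KS} suggest that such cusps can form, but to our knowledge this has not been proved. A related question is whether entropy conditions select a unique solution once regularity is lost. They do for certain smoother kernels \cite{MX}, and there are uniqueness results for the Burgers--Hilbert equation \cite{KV}. These arguments do not apply to $\W\p_x$, which has positive order.

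In this article we prove that peaking occurs and that uniqueness fails. Both happen at the highest wave itself.

Our guide is the supercritical semilinear heat equation, whose singular steady state can be the initial value of regular solutions \cite{NS,GV,SoW}. Equation \eqref{W} has no comparison principle or smoothing, and its self-similar profiles do not solve an ODE. We construct them by gluing a regular steady solution into the singular one, as is done for the heat equation in \cite{CRS}. The regular solution is the analogue of the almost-highest wave of Longuet-Higgins and Fox \cite{LF}, and its oscillating tail makes the matching possible. The passage to solutions of finite energy follows the strategy of Jia and \v Sver\'ak \cite{JS}, with a shooting argument of the type used in \cite{CMM}. No spectral hypothesis or computer assistance is needed.

\subsection{Assumptions and main results}
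Let $\X$ be $\R$ or $\R/P\Z$, where $P>0$ is arbitrary. We represent the latter by $|x|\le P/2$. Throughout, $a=\sqrt{\pi/8}$.

\begin{assumption}\label{ass}
The function $\phi\in C(\X)$ is an even solution of $c\phi-\W\phi=\phi^2$. It satisfies $\phi<c/2$ away from the origin, and
$$
\tfrac c2-\phi(x)=(a+o(1))|x|^{1/2}\quad\text{as } x\to0 .
$$
If $\X=\R$, then $\phi$ decays exponentially.
\end{assumption}

Such waves exist for every period and on the line. Indeed, the highest waves of \cite{EW,TWW,ENW} have these properties, the limit at the origin being the main result of \cite{EMV}.

\begin{theorem}\label{main}
There are numbers $\rho_n\downarrow0$ and bounded continuous functions $\Theta_n\in L^2(\R)$, with $\Theta_n(0)=\sqrt{\rho_n}$, for which the following holds. Let $\phi$ satisfy Assumption \ref{ass}. For each $n$, there are $T_n,\gamma_n>0$ and a solution $u_n\in C((0,T_n];H^2(\X))$ of \eqref{W} such that, as $t\downarrow0$,
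\begin{equation}\label{exp}
u_n(x+ct,t)=\phi(x)-t\,\Theta_n(x/t^2)+O_{L^\infty}(t^{1+\gamma_n}).
\end{equation}
Moreover, with constants depending on $n$ and $\phi$,
\begin{equation}\label{rates}
\|u_n(\cdot+ct,t)-\phi\|_{L^2}\lesssim t^2,\qquad \|\p_xu_n(t)\|_{L^\infty}\approx t^{-1},\qquad \|\W\p_xu_n(t)\|_{L^\infty}\lesssim1 .
\end{equation}
\end{theorem}

We call $u\in C([0,T];L^2(\X))$ an \emph{entropy solution} if $u$ and $\W u_x$ are bounded and
\begin{equation}\label{ent}
\eta(u)_t+\xi(u)_x+\eta'(u)\W u_x\le0
\end{equation}
in distributions, for every convex $\eta\in C^2$, where $\xi'(u)=2u\eta'(u)$. Requiring $\W u_x$ to be bounded makes this class small, and so strengthens the next statement.

\begin{theorem}\label{cor}
Let $\phi$ satisfy Assumption \ref{ass}.
\begin{enumerate}
\item[(a)] (Non-uniqueness) The traveling wave $\phi(x-ct)$ and the functions $u_n$ are entropy solutions with initial value $\phi$. No two of them agree on any interval $[0,T]$. Each is bounded in $C^{1/2}(\X)$, satisfies \eqref{ent} with equality, and conserves $\int u^2$ and $\int(\frac12u\W u+\frac13u^3)$.
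\item[(b)] (Peaking) There is a solution $u\in C([0,T);H^2(\X))$ of \eqref{W}, bounded in $C^{1/2}(\X)$, such that $\|u_x(t)\|_{L^\infty}\approx(T-t)^{-1}$ and $u(t)\to\phi$ in $L^2\cap L^\infty$ as $t\uparrow T$.
\end{enumerate}
\end{theorem}

\noindent{\bf Remarks:}
\begin{enumerate}
\item No selection principle can restore well-posedness in $L^2\cap L^\infty$. The $H^2$ data $u_1(s)$ and $u_2(s)$ both tend to $\phi$ as $s\downarrow0$, while the classical solutions which they generate have different limits.
\item The wave may travel unchanged for any length of time before it follows one of the $u_n$. Thus there is a continuum of solutions.
\item The solution in (b) belongs to the class $H^s$, $s>3/2$, in which \eqref{W} is locally well-posed on the line and on the circle \cite{EEP}. We do not claim that it is $C^\infty$, or that its peaking is stable.
\end{enumerate}

\subsection{Conventions}
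We have $\W f=K*f$. By \cite{EW}, the kernel $K$ is even, positive and decreasing on $(0,\infty)$, it decays exponentially with all derivatives, and $K-K_0$ is smooth, where $K_0(x)=(2\pi|x|)^{-1/2}$. In particular, $|K^{(j)}(x)|\lesssim|x|^{-1/2-j}$. Put
$$
Lf=K_0*f,\qquad \Lambda=\p L .
$$
The operator $\Lambda$ is skew-adjoint, with symbol $i\sgn(k)|k|^{1/2}$. For even functions without enough decay we use, in place of $Lf-Lf(0)$,
$$
\tilde Lf(x)=\int_0^\infty[K_0(x-y)+K_0(x+y)-2K_0(y)]f(y)\,dy .
$$
We write $\jp{y}=(1+y^2)^{1/2}$, and $\|\cdot\|_p$ for the $L^p$ norm. Finally, $\chi$ is a smooth even cutoff, nonincreasing in $|y|$, which equals $1$ for $|y|\le1/10$ and vanishes for $|y|\ge1/5$.

\section{Existence of self-similar solutions}

\subsection{The rescaled equation}
The substitution $u(x,t)=c/2-w(x-ct,t)$ turns \eqref{W} into $w_t=(w^2-\W w)_x$. Now set
$$
w(x,t)=t\,\tilde w(y,\tau),\qquad y=x/t^2,\qquad\tau=\log t .
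$$
With primes denoting derivatives in $y$, we obtain
\begin{equation}\label{sim}
\cn_t(\tilde w):=\tilde w_\tau+\tilde w-2(y+\tilde w)\tilde w'+\Lambda_t\tilde w=0 .
\end{equation}
Here $\Lambda_tf=K_t*f'$ and $K_t(y)=tK(t^2y)$. Comparing symbols gives $\|\Lambda_t-\Lambda\|_{B(L^2)}\lesssim t$. We therefore begin with the stationary problem at $t=0$,
\begin{equation}\label{prof}
\cn(W):=W-2(y+W)W'+\Lambda W=0 .
\end{equation}

The cusp $w_*(y)=a|y|^{1/2}$ satisfies $w_*^2=\tilde Lw_*$ (see \cite[Lemma 2.1]{EMV}), so it solves \eqref{prof}. We look for other solutions $W=w_*+\Theta$ with $\Theta$ decaying. For these,
\begin{equation}\label{prof2}
\cn(W)=\ca_*\Theta-(\Theta^2)',\qquad \ca_*f=f-2yf'-(\cl f)',\qquad \cl=2w_*-L .
\end{equation}

The operator $\cl$ is diagonalized by the Mellin transform, which we normalize by
$$
f^\sharp(z)=\int_0^\infty f(y)y^{-z-1/4}\,dy,\qquad f(y)=\frac1{2\pi i}\int f^\sharp(z)y^{z-3/4}\,dz .
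$$
Let $f$ be even $(+)$ or odd $(-)$. In the variable $s=\log y$, the map $y^{3/4}f\mapsto y^{1/4}Lf$ is convolution with
$$
k_\pm(s)=(2\pi)^{-1/2}e^{-|s|/4}\big[(1-e^{-|s|})^{-1/2}\pm(1+e^{-|s|})^{-1/2}\big].
$$
The binomial series gives $(y^{-1/2}\cl f)^\sharp=D_\pm f^\sharp$, where
\begin{equation}\label{D}
D_\pm=2a-\ell_\pm,\qquad \ell_\pm(z)=\frac1a\sum_{n\ge0,\ (-1)^n=\pm1}\binom{2n}{n}4^{-n}\frac{n+\frac14}{(n+\frac14)^2-z^2}.
\end{equation}
This holds for $|\re z|<1/4$ in the even case and $|\re z|<5/4$ in the odd case. The operator $\tilde L$ has the kernel $k_+(s)-\sqrt{2/\pi}\,e^{s/4}$, and its symbol for $1/4<\re z<9/4$ is again $\ell_+$.

\begin{lemma}\label{symb}
There are $\kappa>0$ and $\delta\in(0,1/8)$ with the following properties.
\begin{enumerate}
\item[(a)] The only zeros of $D_+$ in $|\re z|\le5/4+2\delta$ are $\pm i\kappa$. The only zeros of $D_-$ in $|\re z|<5/4$ are $\pm1/4$. All of them are simple.
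\item[(b)] Along upward oriented lines, $D_+$ has winding number $\pm1$ on $\re z=\pm1/5$, and $D_-$ has winding number $-1$ on $\re z=-3/10$ and on $\re z=-7/10$.
\item[(c)] If $\sigma=\pm1/5$ and $|y|^{1/4-\sigma}f\in L^2$, then
\begin{equation}\label{mel}
\||y|^{1/4-\sigma}f\|_2\approx\||y|^{-1/4-\sigma}\cl f\|_2 .
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{D}, $\im\ell_\pm(z)$ has the sign of $\im z^2$. For real $z^2$, the functions $\ell_\pm$ have positive derivative with respect to $z^2$ between their poles. They tend to zero as $|\im z|\to\infty$ in vertical strips. Furthermore $\ell_+(0)\ge4/a>2a$, while the identity $w_*^2=\tilde Lw_*$ and its derivative say that $\ell_+(5/4)=a$ and $\ell_-(1/4)=2a$. This proves (a). On each line in (b), the symbol starts and ends at $2a$, and meets the real axis just once in between, at a negative value. The sign of $\im z^2$ gives the direction. Part (c) follows from (a) and Plancherel's theorem.
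\end{proof}

\subsection{The steady core}
The next lemma provides a smooth steady solution with which to round off the cusp. It also gives a rate in Assumption \ref{ass}. Its proof is in Appendix \ref{app}.

\begin{lemma}\label{core}
\begin{enumerate}
\item[(a)] There is a smooth even function $Q\approx\jp{x}^{1/2}$, nondecreasing for $x>0$, such that $Q^2=1+\tilde LQ$. The difference $h=Q-w_*$ satisfies $\cl h+h^2=0$ and, as $x\to\infty$,
\begin{equation}\label{tail}
h(x)=-2\re\Big(\frac{J}{D_+'(i\kappa)}x^{-3/4+i\kappa}\Big)+O(x^{-5/4}),\qquad J=\int_0^\infty h^2x^{-3/4-i\kappa}\,dx .
\end{equation}
This expansion can be differentiated any number of times.
\item[(b)] Under Assumption \ref{ass}, the function $\Psi=c/2-\phi$ satisfies, for $x\in\X\setminus\{0\}$ and $j\ge0$,
$$
|\Psi^{(j)}(x)|\lesssim|x|^{1/2-j},\qquad|(\Psi-w_*)^{(j)}(x)|\lesssim|x|^{1/2+\delta-j}.
$$
\end{enumerate}
\end{lemma}

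Our construction depends on the presence of the oscillation in \eqref{tail}. We establish this together with the non-degeneracy of $\cl_Q=2Q-L$. The identity used for even functions is a form of the monotonicity formula of Frank, Lenzmann and Silvestre \cite{FLS}.

\begin{lemma}\label{inner}
If $\jp{x}^{1/20}F\in L^2$ and $\cl_QF=0$, then $F$ is a multiple of $Z=Q-2xQ'$. In particular, $F(0)=0$ implies $F=0$. Moreover, $J\ne0$.
\end{lemma}
\begin{proof}
The equation $\cl h+h^2=0$ is invariant under $h\mapsto\rho^{1/2}h(\cdot/\rho)$. Hence $Z=h-2xh'$ solves $\cl_QZ=0$. Also $Z(0)=1$ and $Z=O(|x|^{-3/4})$.

The operator $L$ gains half a derivative locally, and its kernel is smooth off the diagonal. Iterating $F=LF/(2Q)$ on dyadic intervals, rescaled to unit length, we find that $F$ is smooth and $|F^{(j)}|\lesssim\jp{x}^{-11/20-j}$. We treat the two parities separately.

Let $F$ be even. Multiply $(2QF)'=(LF)'$ by $F$ and integrate over $(0,\infty)$. The antisymmetric kernel $K_0'(x-y)$ contributes nothing, so
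$$
\int_0^\infty Q'F^2\,dx-F(0)^2=\int_0^\infty\!\!\int_0^\infty K_0'(x+y)F(x)F(y)\,dx\,dy\le0 .
$$
The inequality holds because $-K_0'$ is a positive superposition of decaying exponentials on $(0,\infty)$. We will see in a moment that $Q'>0$ there. Thus $F(0)=0$ forces $F=0$, and in general $F=F(0)Z$.

On odd functions, $L$ has the positive kernel $K_0(x-y)-K_0(x+y)$, $x,y>0$. Therefore a nonzero odd solution of $2QG=LG$ which is nonnegative for $x>0$ satisfies $G(x)\gtrsim x$ on bounded subintervals of $(0,\infty)$. This applies to $G=Q'$, which is asymptotic to $\frac a2x^{-1/2}$. If $F$ is odd, it follows that $F/Q'$ is continuous on $[0,\infty)$ and tends to zero at infinity. A positive maximum $\lambda$ of this ratio would contradict the lower bound for $G=\lambda Q'-F$. The same is true of $-F$, so $F=0$.

To prove $J\ne0$, regard $\cl_Q$ as an operator between the spaces of even functions
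$$
Y_1=\{\jp{x}^{9/20}f\in L^2\},\qquad Y_2=\{\jp{x}^{-1/20}f\in L^2\}.
$$
Apply \eqref{mel} with $\sigma=-1/5$. For $|x|\ge R$ write $\cl=\cl_Q-2h$, and absorb the last term by taking $R$ large. For $|x|\le R$ use $2Qf=\cl_Qf+Lf$. The result is
$$
\|f\|_{Y_1}\lesssim\|\cl_Qf\|_{Y_2}+\||x|^{-1/20}Lf\|_{L^2(|x|\le R)}.
$$
The last term is compact, so $\cl_Q$ has closed range. By duality and the first part, the range consists of the functions orthogonal to $Z$.

For $b\in{\bf C}$ let $f_b=(1-\chi)\re(b|x|^{-3/4+i\kappa})$. Since $D_+(i\kappa)=0$, we have $\cl_Qf_b=O(\jp{x}^{-1/2})$, which is in $Y_2$. Choose $b\ne0$ so that $\cl_Qf_b$ is orthogonal to $Z$. Then $\cl_Q(f_b-f)=0$ for some $f\in Y_1$. So $f_b-f$ is a multiple of $Z$ which is not in $Y_1$. If $J$ were zero, \eqref{tail} would give $Z\in Y_1$.
\end{proof}

\subsection{The linearization at the cusp}
The Mellin transform turns $\ca_*f=0$ into a difference equation. We need the following elementary fact, which is also proved in the appendix.

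\begin{lemma}\label{diff}
Let $S$ be holomorphic and free of zeros in a strip around $\re z=x_0$, with a single positive limit as $|\im z|\to\infty$. Suppose that its winding number on this line is $2n$. Then there is a function $E_0$, holomorphic and free of zeros near $x_0-1\le\re z\le x_0$, such that $E_0(z)=S(z)E_0(z-1)$ on $\re z=x_0$ and
$$
\log|E_0(z)|=-2\pi n|\im z|+o(|\im z|).
$$
\end{lemma}

Let $Y_*$ be the space of functions with $|y|^{1/20}\jp{y}^{1/2}f\in L^2$. Note that $Y_*\subset L^1$.

\begin{lemma}\label{outer}
\begin{enumerate}
\item[(a)] If $f\in Y_*$ and $\ca_*f=0$, then $f=0$.
\item[(b)] There are $c_1\in{\bf C}\setminus\{0\}$, a real function $g_0\in C_c^\infty(\R\setminus\{0\})$, and a real function $p\in L^1$ with
\begin{equation}\label{pexp}
p(y)=\re(c_1|y|^{-3/4+i\kappa})+O(|y|^{-11/20}),\qquad y\ne0,
\end{equation}
which have the following property. If $f\in Y_*$, $F\in L^\infty$ and $\ca_*f=F'+\mu g_0$ in distributions, then $\mu=\int pF$.
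\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $E_\pm$ be the Mellin transforms of the even and odd parts of $f$. They belong to the Hardy space of the strip $-3/10<\re z<1/5$. Almost everywhere on $\re z=1/5$, the equation reads
$$
(z-\tfrac14)D_\pm(z)E_\pm(z)=(\tfrac72-2z)E_\mp(z-\tfrac12).
$$
The relation with the lower sign extends $E_+$ to the Hardy space of $-4/5<\re z<1/5$. Since $D_-(-1/4)=0$, it also gives $E_+(-3/4)=0$. Eliminating $E_-$, we obtain $E_+(z)=S(z)E_+(z-1)$ on $\re z=1/5$, where
$$
S(z)=\frac{(\frac72-2z)(\frac92-2z)}{(z-\frac14)(z-\frac34)D_+(z)D_-(z-\frac12)} .
$$
By Lemma \ref{symb}, $S$ has winding number zero. With $E_0$ from Lemma \ref{diff}, the quotient $E_+/E_0$ extends by Morera's theorem to an entire function of period one. It has subexponential growth, so it is constant. It vanishes at $-3/4$. Hence $E_+=0$, and then $E_-=0$.

(b) We solve the adjoint equation
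\begin{equation}\label{adj}
3\psi+2yp+\cl p=0,\qquad p=\psi' .
\end{equation}
In terms of the Mellin transforms $E_\pm$ of the even and odd parts of $p$, its derivative reads
\begin{equation}\label{adj2}
(z-\tfrac14)D_\pm(z)E_\pm(z)=-(2z+\tfrac52)E_\mp(z-\tfrac12).
\end{equation}
This time we work on $\re z=-1/5$, with
$$
S(z)=\frac{(2z+\frac52)(2z+\frac32)}{(z-\frac14)(z-\frac34)D_+(z)D_-(z-\frac12)} .
$$
The rational factor has two zeros to the left of the line and two poles to the right. So the winding number of $S$ is $2+1+1=4$. Take $E_0$ from Lemma \ref{diff} and set
$$
E_+(z)=\cos(2\pi z)E_0(z),\qquad -\tfrac65\le\re z\le-\tfrac15 .
$$
This function decays exponentially, and its only zeros are $-1/4$ and $-3/4$. Define $E_-$ for $-7/10\le\re z\le1/5$ by \eqref{adj2} with the lower sign. It is holomorphic, because $E_+(-3/4)=0$ cancels the zero of $D_-$. The relation with the upper sign then holds as well. The formula $E_+(z)=S(z)E_+(z-1)$ continues $E_+$ up to $\re z=1/5$. Its only singularities are simple poles at $\pm i\kappa$, and the residues are nonzero.

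Define $p$ by Mellin inversion on $\re z=-1/5$. Moving the contour to $\re z=1/5$ gives \eqref{pexp}, after we pass to a real or imaginary part for which $c_1\ne0$. Moving it to $\re z=-7/10$ gives $p=O(|y|^{-29/20})$. Also $\int p=0$, since $E_+(-1/4)=0$. Thus $\psi=\int_{-\infty}^yp$ decays at both ends. The left side of \eqref{adj} is constant on each half-line and tends to zero at infinity, so it vanishes.

Choose $g_0$ with $\int\psi g_0=1$. The equation in (b) says that
$$
(2yf+\cl f+F)'=3f-\mu g_0\in L^1 .
$$
Multiply by $\psi$ and integrate by parts. Since $|y|^{9/20}p\in L^2$, we may move $\cl$ from $f$ to $p$. By \eqref{adj}, what remains is $\mu=\int pF$.
\end{proof}

\subsection{Solvability of \eqref{prof}}
For small $\rho>0$, our approximate solution is
$$
W_\rho=w_*+\chi h_\rho,\qquad h_\rho(y)=\rho^{1/2}h(y/\rho).
$$
It equals $\rho^{1/2}Q(y/\rho)$ near the origin, so it is smooth. Put $r=(y^2+\rho^2)^{1/2}$ and $m=r^{1/20}\jp{y}^{1/2}$, and define
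$$
\|f\|=\|mf\|_2,\qquad\tn{f}=\sum_{j=0}^2\|r^jf^{(j)}\|,\qquad\tn{g}_*=\sum_{j=0}^2\|(r/\jp{y})^{1/3}r^jg^{(j)}\| .
$$
The space $Y=\{\tn{f}<\infty\}$ does not depend on $\rho$. Unless stated otherwise, neither do the constants in this subsection. We have
\begin{equation}\label{emb}
\|f\|_1\lesssim\|f\|,\qquad\|g\|_1\lesssim\tn{g}_*,\qquad|f|+r|f'|\lesssim r^{-11/20}\tn{f}.
\end{equation}
Since $\cl h_\rho+h_\rho^2=0$,
$$
\cn(W_\rho)=\chi\rho^{1/2}Z(y/\rho)-2y\chi'h_\rho-\big[(\chi^2-\chi)h_\rho^2+\chi Lh_\rho-L(\chi h_\rho)\big]' .
$$
By \eqref{tail}, the $j$th derivative of this function is $O(\rho^{5/4}r^{-3/4-j}\jp{y}^{-3/4})$. Therefore
\begin{equation}\label{res}
\tn{\cn(W_\rho)}_*\lesssim\rho^{5/4}.
\end{equation}

Given $\tilde f\in Y$ with $\tn{\tilde f}\le\rho^{6/5}$, let
$$
q=y+W_\rho+\tilde f,\qquad\ca f=f-2qf'-2W_\rho'f+\Lambda f .
$$
If $\tilde f=f$, then $\cn(W_\rho+f)=\cn(W_\rho)+\ca f$. The function $y+w_*$ vanishes at $y=-a^2$, where $w_*'=-1/2$. Fix a small interval $I$ around this point. By \eqref{emb}, we have $|\tilde f|+r|\tilde f'|\lesssim\rho^{3/20}r^{1/2}$. So for small $\rho$, the coefficient $q$ has exactly one zero, which lies in $I$, and
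\begin{equation}\label{ell}
|q|\gtrsim r^{1/2}\jp{y}^{1/2}\quad\text{outside }I.
\end{equation}

\begin{lemma}\label{reg}
If $f,\ca f\in Y$ and $R$ is large, then
\begin{align}
\tn{f}&\lesssim\|f\|+\tn{\ca f}_*,\label{reg1}\\
\|1_{|y|\ge R}f\|^2&\lesssim R^{-9/20}\|f\|^2+\|f\|\,\|1_{|y|\ge R/10}\ca f\| .\label{reg2}
\end{align}
The same holds for $\ca+\lambda$, $\lambda\ge0$, with constants depending on $\lambda$.
\end{lemma}
\begin{proof}
Split $K_0$ smoothly at the distance $\eta r(y)$, and move all derivatives onto the far part of the kernel. With $M$ the maximal function, this gives
$$
r^{j+1/2}|\p^j\Lambda f|\le C\eta^{1/2}M(r^{j+1}f^{(j+1)})+C_\eta Mf,\qquad j=0,1 .
$$
The weight $r^{1/10}$ is in $A_2$, uniformly in $\rho$. Hence
$$
\|(r/\jp{y})^{1/2}r^j\p^j\Lambda f\|\le C\eta^{1/2}\tn{f}+C_\eta\|f\| .
$$
Outside $I$, we solve for $f'$ and $f''$ in the formulas for $\ca f$ and $(\ca f)'$. By \eqref{ell}, the part of $\tn{f}$ coming from this region is at most $C\eta^{1/2}\tn{f}+C_\eta\|f\|+C\tn{\ca f}_*$.

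Let $\zeta$ be a cutoff to a slightly larger interval than $I$. Multiply $(\ca f)''$ by $\zeta^2f''$ and integrate by parts, which is justified by mollification. The principal term is
$$
\int\zeta^2(1-3q'-2W_\rho')(f'')^2 ,
$$
and its coefficient is close to $1-\frac32+1=\frac12$. The term containing $\zeta'$ is supported outside $I$. The term $\int\zeta^2f''\Lambda f''$ reduces to a commutator of order $-1/2$ and a smooth far-field contribution. By interpolation, it and the terms of lower order are bounded by $\eta\tn{f}^2+C_\eta\|f\|^2$. Taking $\eta$ small proves \eqref{reg1}.

Next, multiply $\ca f$ by $\omega f$, where $\omega=m^2(1-\chi(y/R))$. Since $q\omega'\ge0$, the local terms contribute at least $\int\omega f^2$. By antisymmetry, the nonlocal term is bounded by the quadratic form in $m|f|$ with kernel
$$
\frac{|\omega(x)-\omega(y)|}{m(x)m(y)|x-y|^{3/2}} .
$$
Where $|x|\approx|y|$, this kernel has norm $O(R^{-1/2})$ by Schur's test. Elsewhere its Hilbert--Schmidt norm is $O(R^{-9/20})$. This proves \eqref{reg2}. In both integrations, $\lambda$ adds a term of the favorable sign.
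\end{proof}

\begin{lemma}\label{inv}
For small $\rho$ and $g\in Y$, there is a unique pair $(f,\mu)\in Y\times\R$ such that
$$
\ca f=g+\mu g_0,\qquad f(0)=0 .
$$
It satisfies $\tn{f}+|\mu|\lesssim\tn{g}_*$.
\end{lemma}
\begin{proof}
Suppose that the estimate fails. By \eqref{reg1}, there is a sequence $\rho\to0$, with corresponding $\tilde f,f,g,\mu$, along which
$$
\|f\|+|\mu|=1,\qquad\tn{f}\lesssim1,\qquad\tn{g}_*\to0 .
$$
Write the equation as
\begin{equation}\label{div}
(2qf-Lf)'=3f+2\tilde f'f-g-\mu g_0 .
\end{equation}
By \eqref{emb}, $\|\tilde f'f\|_1\lesssim\rho^{6/5}\|r^{-8/5}\|_2\lesssim\rho^{1/10}$.

\emph{The outer region.} Along a subsequence, $\mu\to\mu_*$ and $f\to f_*\in Y_*$, in $L^1$ and locally uniformly away from the origin. By \eqref{div}, $\ca_*f_*=\mu_*g_0$ in distributions on $\R$. Lemma \ref{outer} gives first $\mu_*=0$ and then $f_*=0$. Together with \eqref{reg2}, this shows that $\|1_{|y|\ge1/R}f\|\to0$ for each $R$. Moreover, the right side of \eqref{div} tends to zero in $L^1$, and $2qf-Lf\to0$ in $L^1(1,2)$. Hence
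\begin{equation}\label{unif}
\|2qf-Lf\|_\infty\to0 .
\end{equation}

\emph{The core.} The functions $F(x)=\rho^{11/20}f(\rho x)$ are bounded in $H^2_{loc}$, and $\jp{x}^{1/20}F$ is bounded in $L^2$. By \eqref{unif}, every weak limit solves $\cl_QF=0$ and vanishes at the origin. So $F\to0$ locally uniformly, by Lemma \ref{inner}. In particular, $\|1_{|y|\le R\rho}f\|\to0$ for each $R$.

\emph{The intermediate region.} We estimate $\||y|^{-9/20}\cl f\|_2$. The contribution of $|y|\ge1$ tends to zero by the first step. For $|y|\le1$, write
$$
\cl f=(2qf-Lf)+2(w_*-q)f .
$$
The first term is handled by \eqref{unif}. The contributions of the second term from $|y|\le R\rho$ and from $|y|\ge1/R$ tend to zero by the preceding steps. In between, $|w_*-q|\lesssim(R^{-1/2}+\rho^{3/20})|y|^{1/2}$. Thus \eqref{mel} gives $\limsup\||y|^{1/20}f\|_2\lesssim R^{-1/2}$. Since $R$ is arbitrary, $\|f\|+|\mu|\to0$, which is a contradiction.

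For existence, fix $\rho$ and regard $\ca$ as a closed operator on $Y$, with domain $\{f\in Y:\ca f\in Y\}$. Lemma \ref{reg} gives, for each $\lambda\ge0$ and a suitable $R$,
$$
\tn{f}\le C_\lambda\big(\tn{(\ca+\lambda)f}+\|f\|_{L^2(|y|\le R)}\big).
$$
So $\ca+\lambda$ is semi-Fredholm, and its index does not depend on $\lambda$. For large $\lambda$ it is invertible, by the usual energy method for transport equations. Here one commutes twice with $\p$ and $y\p$, using $[y\p,\Lambda]=-\Lambda/2$ and the boundedness of $[\Lambda,m]m^{-1}$ on $L^2$. The index is therefore zero. Adding one unknown and one constraint preserves the index, so uniqueness implies existence.
\end{proof}

We now choose $\rho$ to remove the multiplier $\mu$.

\begin{theorem}\label{profile}
There are arbitrarily small $\rho>0$ for which \eqref{prof} has a solution $W=W_\rho+f$ with $f(0)=0$ and $\tn{f}\lesssim\rho^{5/4}$. In particular, $W(0)=\sqrt\rho$.
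\end{theorem}
\begin{proof}
Let $f(\tilde f,\rho)$ and $\mu(\tilde f,\rho)$ be given by Lemma \ref{inv} with $g=-\cn(W_\rho)$. By \eqref{res}, $\tn{f}\lesssim\rho^{5/4}$.

Suppose for the moment that $f=\tilde f$. Then $\cn(W_\rho+f)=\mu g_0$. By \eqref{prof2} and Lemma \ref{outer}, $\mu=\int p\,\Theta^2$, where $\Theta=\chi h_\rho+f$. According to \eqref{emb},
$$
\rho^{-1/2}\Theta(\rho x)=\chi(\rho x)h(x)+O(\rho^{1/5}\jp{x}^{-11/20}).
$$
Inserting this and \eqref{pexp}, we obtain, uniformly in $f$,
\begin{equation}\label{mu}
\mu=\rho^{5/4}\big[2\re(c_1\bar J\rho^{i\kappa})+o(1)\big].
\end{equation}

We know that $c_1\bar J\ne0$. Take $\rho_-$ arbitrarily small with $c_1\bar J\rho_-^{i\kappa}>0$, and put $\rho_+=e^{\pi/\kappa}\rho_-$. The norms $\tn{\cdot}$ are uniformly equivalent for $\rho\in[\rho_-,\rho_+]$. Let $\mathcal B$ be the closed ball of radius $\rho_-^{11/9}$ for one of them, and note that $6/5<11/9<5/4$. Let $\Pi_0$ be the nearest point map from $\R$ to $[\rho_-,\rho_+]$. Then
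$$
(\tilde f,\rho)\mapsto\big(f(\tilde f,\rho),\ \Pi_0(\rho+\mu(\tilde f,\rho))\big)
$$
sends $\mathcal B\times[\rho_-,\rho_+]$ into itself. It is continuous for the weak topology of $\mathcal B$, by the uniqueness in Lemma \ref{inv}. The Schauder--Tychonoff theorem provides a fixed point. A fixed point with $\rho=\rho_-$ would have $\mu\le0$, and one with $\rho=\rho_+$ would have $\mu\ge0$. Both contradict \eqref{mu}. Thus $\rho$ is an interior point, and $\mu=0$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{cor}: the solutions of the full equation}

Fix a profile $W=w_*+\Theta$ from Theorem \ref{profile}. From now on, constants may depend on $W$ and $\phi$. We first take $\X=\R$, and treat the periodic case in Section \ref{per}.

\subsection{The approximate solution}
The highest wave corresponds to the solution $\Psi_t(y)=t^{-1}\Psi(t^2y)$ of \eqref{sim}. By Lemma \ref{core}(b), the difference $e_t=\Psi_t-w_*$ satisfies
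\begin{equation}\label{et}
|e_t^{(j)}(y)|\lesssim t^{2\delta}|y|^{1/2+\delta-j}.
\end{equation}
Define
$$
B=(1-\chi)\Psi_t,\qquad G_0=W-(1-\chi)w_*\in Y,\qquad U=B+G_0 .
$$
Thus $U=W+(1-\chi)e_t=\Psi_t+\Theta-\chi e_t$. The equations for $\Psi_t$, $W$ and $w_*$ give
$$
\cn_t(U)=2y\chi'e_t-(U^2-W^2-\Psi_t^2+w_*^2)'+(\Lambda_t-\Lambda)\Theta-\Lambda_t(\chi e_t).
$$
Each term is $O(t^{2\delta})$ in $L^2$. For the second term, note that $(\Psi_t^2-w_*^2)'=O(t^{2\delta})$ near the origin, and that the bracket equals $2e_t\Theta$ outside the support of $\chi$. For the last, note that $\|\chi e_t\|_{H^1}\lesssim t^{2\delta}$.

Write $\tilde w=U+v$. Then \eqref{sim} becomes
\begin{equation}\label{veq}
v_\tau+\ca_Wv=\mathcal F:=\big(v^2+2(1-\chi)e_tv\big)'-(\Lambda_t-\Lambda)v-\cn_t(U),
\end{equation}
where $\ca_Wv=v-2yv'-2(Wv)'+\Lambda v$. Put $N(v)=\|\jp{y}^{5/4}v''\|_2$. By interpolation,
$$
\|v'\|_\infty\lesssim\|v\|_2^{1/4}N(v)^{3/4},\qquad\|\jp{y}^{5/8}v'\|_2\lesssim\|v\|_2+N(v).
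$$
Since $\delta<1/8$, it follows that
\begin{equation}\label{F}
\|\mathcal F\|_2\le C_A\big(\|v\|_2^{5/4}+t^{2\delta}\big)\quad\text{whenever }\|v\|_2+N(v)\le A .
\end{equation}

\subsection{The energy estimates}
The function $y+W$ has a single zero $y_0$, and it has the sign of $y-y_0$. Also $W'(y_0)$ is close to $-1/2$, and $W'\to0$ at infinity. We claim that there are smooth positive weights $\omega_0,\omega_2$ and $\nu>0$ such that
\begin{equation}\label{wts}
(y+W)\omega_0'\ge(W'-2)\omega_0,\qquad(y+W)\omega_2'\ge(5W'+2+\nu)\omega_2 ,
\end{equation}
where $\omega_0$ and $|y|^{-5/2}\omega_2$ are constant near each of $\pm\infty$. Indeed, near $y_0$ both right sides are negative, so any weights which are nondecreasing in $|y-y_0|$ will do. Near infinity the stated behavior suffices. On the remaining compact set, $y+W$ does not vanish, and we take the logarithmic derivatives large, with the sign of $y-y_0$.

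\begin{lemma}\label{semi}
The semigroup $e^{-\tau\ca_W}$ on $L^2$ has essential spectral radius at most one.
\end{lemma}
\begin{proof}
The semigroup exists because $W$ is Lipschitz and $\Lambda$ is a skew-adjoint multiplier. For $f(\tau)=e^{-\tau\ca_W}f(0)$,
$$
\frac12\frac d{d\tau}\int\omega_0f^2=\int\big[(W'-2)\omega_0-(y+W)\omega_0'\big]f^2+\frac12\int f[\Lambda,\omega_0]f .
$$
The first integral on the right is nonpositive. The commutator is compact, since its kernel is weakly singular on a bounded set and square integrable outside it. Hence, along any sequence $f(0)\rightharpoonup0$,
$$
\int\omega_0f(1)^2\le\int\omega_0f(0)^2+o(1).
$$
So $e^{-\ca_W}$ has essential norm at most one on $L^2(\omega_0\,dy)$.
\end{proof}

We use the $H^2$ solutions of \eqref{W} given by \cite{EEP}. Because $K$ decays exponentially, the standard energy estimates propagate polynomial weights. Thus $N(v)$ remains finite for as long as such a solution exists.

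\begin{lemma}\label{high}
There are $\eta_0,C_0>0$ with the following property. If $v$ solves \eqref{veq} and $t+\|v\|_2+\|v\|_{C^1}\le\eta_0$ on $[\tau_0,\tau]$, then $N(v(\tau))\le C_0(1+N(v(\tau_0)))$.
\end{lemma}
\begin{proof}
Let $G=\tilde w-B=G_0+v$. Differentiating \eqref{sim} twice, we find
$$
G''_\tau-2(y+\tilde w)G'''-(3+6\tilde w')G''+\Lambda_tG''=6B''G'+2B'''G-\cn_t(B)'' .
$$
Here $|B^{(j)}|\lesssim\jp{y}^{1/2-j}$. Outside the support of $\chi$ we have $\cn_t(B)=-\Lambda_t(\chi\Psi_t)$, so $|\cn_t(B)''|\lesssim\jp{y}^{-7/2}$ everywhere. Therefore
\begin{multline*}
\frac12\frac d{d\tau}\int\omega_2(G'')^2\le\int\big[(5\tilde w'+2)\omega_2-(y+\tilde w)\omega_2'\big](G'')^2\\
-\int\omega_2G''\Lambda_tG''+CN(G)(1+\|G\|_{H^1}).
\end{multline*}
By \eqref{et} and \eqref{wts}, the bracket is at most $-\nu\omega_2/2$ if $\eta_0$ is small.

In the nonlocal term, split the kernel $K_t'(x-y)$ with the symmetric cutoff
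$$
\chi\Big(\frac{x-y}{\eta(1+x^2+y^2)^{1/2}}\Big).
$$
In the near part, antisymmetry produces the factor $\omega_2(x)-\omega_2(y)$, and Schur's test gives the bound $C\eta^{1/2}N(G)^2$. In the far part we integrate by parts twice. The resulting kernel is at most $C_\eta(\jp{x}+\jp{y})^{-7/2}$, which gives the bound $C_\eta N(G)\|G\|_2$. Choosing $\eta$ small and interpolating $\|G\|_{H^1}$, we arrive at
$$
\frac d{d\tau}\int\omega_2(G'')^2\le-\frac\nu2\int\omega_2(G'')^2+C .
$$
Since $N(G_0)<\infty$, the lemma follows.
\end{proof}

\subsection{Construction of the solutions}\label{shoot}
By Lemma \ref{semi}, we can choose $\gamma\in(0,2\delta)$ so that $e^{-\ca_W}$ has no spectrum on the circle of radius $e^\gamma$. The spectral projection $\Pi$ for the exterior of this circle has finite rank. There are $\gamma_-<\gamma<\gamma_+$ and a Euclidean norm $|\cdot|$ on the range of $\Pi$ such that
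$$
\|e^{-\tau\ca_W}(1-\Pi)\|_{B(L^2)}\lesssim e^{\gamma_-\tau}\quad(\tau\ge0),\qquad\frac d{d\tau}|e^{-\tau\ca_W}\Pi f|\ge\gamma_+|e^{-\tau\ca_W}\Pi f| .
$$
By density, there is a linear map $\iota$ from the range of $\Pi$ to $C_c^\infty$ such that $\Pi\iota$ is the identity.

Let $\tau_0<\tau_1$, where $\tau_1$ is very negative and will not depend on $\tau_0$. For $|b|\le e^{\gamma\tau_0}$, solve \eqref{veq} with $v(\tau_0)=\iota b$. This corresponds to initial data in $H^2$ for \eqref{W}. We claim that, as long as $\tau\le\tau_1$ and $|\Pi v|\le e^{\gamma\tau}$,
\begin{equation}\label{boot}
\|v(\tau)\|_2\le C_1e^{\gamma\tau},\qquad N(v(\tau))\le C_1
\end{equation}
for a large fixed $C_1$. Assume these bounds with $2C_1$. Then Lemma \ref{high} applies and recovers the second one. By \eqref{F},
\begin{equation}\label{small}
\|\mathcal F(\tau)\|_2\le o(1)e^{\gamma\tau},
\end{equation}
where $o(1)\to0$ as $\tau_1\to-\infty$. Duhamel's formula for $(1-\Pi)v$ then recovers the first one. This proves the claim. In particular, the solution continues in $H^2$ during this time.

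By \eqref{small}, the function $e^{-\gamma\tau}|\Pi v|$ has positive derivative when it reaches the value one. Suppose that it reached one in $[\tau_0,\tau_1)$ for every $b$. The first time at which it does so would then depend continuously on $b$. The value of $e^{\gamma(\tau_0-\tau)}\Pi v$ at that time would define a retraction of the ball $|b|\le e^{\gamma\tau_0}$ onto its boundary, which is impossible. So for some $b$, the bounds \eqref{boot} hold on all of $[\tau_0,\tau_1]$. If $\Pi=0$, we simply take $b=0$.

Now let $\tau_0\to-\infty$, and put $T=e^{\tau_1}$. On compact subintervals of $(0,T]$, the corresponding solutions $u$ are bounded in $H^2$, and $u_t$ is bounded in $H^1$. A subsequence converges weakly and locally uniformly to a solution which satisfies \eqref{boot} for all $\tau\le\tau_1$. By uniqueness of Lipschitz solutions and local well-posedness, it belongs to $C((0,T];H^2)$. We have
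$$
u(x+ct,t)=\phi(x)-t\,(\Theta-\chi e_t+v)(x/t^2),\qquad\|v\|_{C^1}\lesssim t^{\gamma/4}.
$$
This proves \eqref{exp} and the first bound in \eqref{rates}. The second holds because $\tilde w'\to W'$ uniformly. For the third, $-\W u_x=\Lambda_tG+K_t*B'$. Here $G$ is bounded in $H^2$. The last term is bounded as well, because $B'$ is odd and $O(\jp{y}^{-1/2})$. Letting $W$ run through the profiles of Theorem \ref{profile} proves Theorem \ref{main} on the line.

\subsection{The periodic waves}\label{per}
Norms in $y$ are now taken over $|y|\le P/(2t^2)$. Let $\theta$ be a smooth function of $x=t^2y$, equal to one near zero and supported in $|x|<P/2$. We replace $G_0$ by $\theta G_0$, and extend $B$ and $U$ periodically. The cutoff commutes with $\p_\tau-2y\p_y$. Furthermore $\tilde w\,\p_y\theta=O(t)$, and $[\Lambda_t,\theta]$ has norm $O(t)$ into $L^2(\R)$, both from $L^2(\R)$ and from periodic $L^2$ functions. The latter uses the exponential decay of $K$. Consequently the residual is still $O(t^{2\delta})$.

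For the same reasons, $\theta v$ solves \eqref{veq} on the line, with a source obeying \eqref{F}. On the support of $1-\theta$ we have $U'=O(t)$, so the $L^2$ energy identity gives
$$
\frac d{d\tau}\|(1-\theta)v\|_2\le-\|(1-\theta)v\|_2+C_A\big(\|v\|_2^{5/4}+t^{2\delta}\big).
$$

In Lemma \ref{high}, use the weight $\omega=\theta\omega_2+(1-\theta)t^{-5}$, and measure $|y|$ from the nearest crest. Where $\theta\ne1$, this weight is $t^{-5}$ times a smooth positive function of $x$. There the bracket in the energy inequality becomes
$$
(5\tilde w'+2)\omega+\tfrac12\omega_\tau-(y+\tilde w)\omega'=\big(-\tfrac12+O(\eta_0)\big)\omega .
$$
The rest of that proof is unchanged. Section \ref{shoot} now applies with $\Pi(\theta v)$ in place of $\Pi v$. This completes the proof of Theorem \ref{main}.

\subsection{Non-uniqueness and peaking}
We now prove Theorem \ref{cor}. For $t>0$ the function $u_n$ is $C^1$, so \eqref{ent} holds with equality and the two integrals are conserved. Since $u_n(t)\to\phi$ in $L^2\cap L^\infty$, conservation extends to $t=0$. The $C^{1/2}$ bound follows from \eqref{rates} for distances below $t^2$. For larger distances it follows from \eqref{exp} and $\phi\in C^{1/2}$.

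The wave $\phi$ is in $W^{1,1}$, and $\W\phi'=-(\Psi^2)'$ is bounded by Lemma \ref{core}(b). The chain rule therefore gives equality in \eqref{ent} for $\phi(x-ct)$ too. By \eqref{exp},
$$
u_n(ct,t)=\tfrac c2-(\sqrt{\rho_n}+o(1))\,t,
$$
so all these solutions are distinct. This proves (a).

Equation \eqref{W} is invariant under $(x,t)\mapsto(-x,-t)$, and $\phi$ is even. Thus $u(x,t)=u_1(-x,T_1-t)$ has the properties in (b). \qed

\appendix
\section{Postponed proofs}\label{app}

\begin{proof}[Proof of Lemma \ref{core}]
\emph{Existence of $Q$.} By \cite{ENW}, for each $\lambda\in(0,1)$ there is a smooth even solitary wave $\phi_\lambda$, strictly decreasing for $x>0$, whose speed $c_\lambda\in(1,2)$ satisfies
$$
\epsilon:=\tfrac12c_\lambda-\phi_\lambda(0)=(1-\lambda)(1-\tfrac12c_\lambda).
$$
The function $w=c_\lambda/2-\phi_\lambda$ solves
\begin{equation}\label{second}
w(x)^2-\epsilon^2=\int_0^\infty[K(x-y)+K(x+y)-2K(y)]\,w(y)\,dy .
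\end{equation}
The bracket has integral zero, and the integral of its absolute value against $y^{1/2}$ is $O(x)$. Hence the finite number $A=\sup_{x>0}(w-\epsilon)x^{-1/2}$ satisfies $A^2\lesssim A$. That is, $w\le\epsilon+C|x|^{1/2}$.

For a lower bound, integrate
$$
2w(x)w'(x)=\int_0^\infty[K(x-y)-K(x+y)]\,w'(y)\,dy
$$
over $(R/2,R)$, and keep only $y\in(R/2,R)$. The kernel there is at least $K(R/2)-K(R)\gtrsim R^{-1/2}$ for small $R$. Dividing by $\int_{R/2}^Rw'$ gives $w(R)\gtrsim R^{1/2}$, uniformly in $\lambda$. This argument is from \cite{EW,ENW}.

Thus $\epsilon^{-1}w(\epsilon^2x)\approx\jp{x}^{1/2}$ on intervals which exhaust $\R$ as $\lambda\to1$. Consider an interval on which $\jp{x}\approx R$, and rescale it to unit length. There \eqref{second} expresses the square of a function bounded away from zero as an operator of order $-1/2$ applied to that function, plus a smooth far-field term. Iteration bounds the $j$th derivative by $C_j\jp{x}^{1/2-j}$. A subsequence therefore converges to a solution of $Q^2=1+\tilde LQ$ with the same bounds. The same iteration gives the first estimate in (b) on bounded sets. On the line, the derivatives of $\phi$ also decay exponentially, by interpolation.

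\emph{Convergence to the cusp.} The function $V(s)=e^{-s/2}Q(e^s)$ satisfies
$$
V^2=k*V+e^{-s},\qquad k(s)=e^{-5s/4}\big(k_+(s)-\sqrt{2/\pi}\,e^{s/4}\big).
$$
The kernel $k$ is integrable, is $O(e^{-|s|})$ at infinity, and has Fourier symbol $\ell_+(5/4+i\xi)$. For $s\ge-1$, the function $V$ is bounded above and below, and its derivatives are bounded. Let $V_R$ be $V$ multiplied by a cutoff which is one on $[0,R]$ and vanishes outside $[-1,R+1]$. Then $V_R^2-k*V_R$ is bounded in $L^1$, uniformly in $R$. Multiplying by $V_R'$ and using Plancherel's theorem, we get
$$
\int\xi\im\ell_+(\tfrac54+i\xi)\,|\widehat{V_R}(\xi)|^2\,d\xi=O(1).
$$
By \eqref{D}, the multiplier is at least a constant times $\xi^2\jp{\xi}^{-4}$. So $V_R'$ is bounded in $H^{-2}$, and the translates $V'(\cdot+s)$ tend to zero in distributions as $s\to\infty$. Since $V''$ is bounded, $V'\to0$. It follows that $V^2-aV\to0$, and hence $V\to a$.

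\emph{The rate.} Let $g$ be $V-a$, smoothly cut off to $s\ge0$, and let $0<\sigma<1$. Then
$$
2ag-k*g=-g^2+O(\min(1,e^{-\sigma s})).
$$
By Lemma \ref{symb} and Wiener's lemma, the inverse of $2a-k*$ is convolution with a measure whose total variation integrates $1+e^{\sigma s}$. It is therefore bounded in the norm $\sup\min(e^{\sigma s},n)|g(s)|$, uniformly in $n$. Since $g\to0$, the quadratic term can be absorbed up to a constant. Letting $n\to\infty$ gives $g=O(e^{-\sigma s})$. By interpolation the same holds for all derivatives, for every $\sigma<1$.

For (b), use \eqref{second} with $w=\Psi$ and $\epsilon=0$. For small $x$, replacing $K$ by $K_0$ and $\Psi$ by $\chi\Psi$ costs $O(x^2)$. Let $g$ be $e^{-s/2}\Psi(e^s)-a$, cut off to a neighborhood of $-\infty$. It tends to zero by Assumption \ref{ass}, and it solves the equation above with an error $O(\min(1,e^{s/2}))$. The same argument, now with the weight $e^{-2\delta s}$, gives $g=O(e^{2\delta s})$. Interpolation gives the second estimate in (b).

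\emph{The expansion.} For $1/4<\re z<3/4$, the equation $2w_*h-\tilde Lh=1-h^2$ has the Mellin transform
$$
D_+(z)h^\sharp(z)=\int_0^\infty(1-h^2)x^{-z-3/4}\,dx .
$$
The right side continues to $\re z>-3/4$, with only a simple pole at $1/4$, and it decays rapidly on vertical lines. To the left of the pole it equals $-\int_0^\infty h^2x^{-z-3/4}dx$. Since $D_+$ also has a pole at $1/4$, the only poles of $h^\sharp$ in $|\re z|<3/4$ are at $\pm i\kappa$. Moving the inversion contour to $\re z=-1/2$ gives \eqref{tail} and its derivatives. Finally, $\cl h+h^2$ is constant and tends to zero at infinity, so it vanishes.
\end{proof}

\begin{proof}[Proof of Lemma \ref{diff}]
Let $S_\infty$ be the limit of $S$, and choose the branch of $\log S$ which tends to $\log S_\infty\pm2\pi in$ at $x_0\pm i\infty$. For $x_0-1<\re z<x_0$, put
$$
\varphi(z)=\frac\pi{2i}\int_{\re\zeta=x_0}\frac{\log S(\zeta)}{\sin^2\pi(z-\zeta)}\,d\zeta .
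$$
Shifting the contour extends $\varphi$ slightly past both edges of the strip. The kernel has integral one, so $\varphi\to\log S_\infty\pm2\pi in$ as $\im z\to\pm\infty$. The residue theorem gives $\varphi(z)-\varphi(z-1)=S'(z)/S(z)$. Comparing limits, we conclude that $\int_{z-1}^z\varphi=\log S(z)$. The exponential of a primitive of $\varphi$ has the required properties.
\end{proof}

\end{document}
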